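# Invertibility of noncommutative polynomials in discrete random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider independent $N\times N$ random matrices with i.i.d. subgaussian entries, for instance random signs, and a nonzero noncommutative polynomial of arbitrary degree. We prove that the polynomial evaluated at these matrices is singular with exponentially small probability, and we bound the lower tail of its least singular value down to that level. No density is assumed. For Wigner matrices, and for polynomials involving adjoints, the same conclusions hold with error $e^{-c\sqrt N}$, except for a parity obstruction which we identify.

## 1. Introduction

Let $\xi$ be a centered subgaussian random vector in $\mathbb R^d$ with identity covariance, and let $\xi_{ij}$, $1\le i,j\le N$, be independent copies of $\xi$. Define a tuple $X=(X_1,\dots,X_d)$ of $N\times N$ matrices by
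$$X_k(i,j)=N^{-1/2}\xi_{ij,k}.\tag{1.1}$$
The basic example is a tuple of independent sign matrices. Komlós [14] showed that one sign matrix is invertible with probability tending to one, and Kahn, Komlós and Szemerédi [12] showed that the exceptional probability is exponentially small. Writing $s_{\min}$ for the least singular value, we have the following quantitative form, due to Rudelson and Vershynin [17].

**Theorem 1.1.** *There are $c,C>0$ such that $\mathbf P(s_{\min}(X_1)\le s)\le CNs+Ce^{-cN}$ for all $s\ge0$.*

Our subject is the same question for $P(X)$, where $P\in\mathbb C\langle x_1,\dots,x_d\rangle$ is a noncommutative polynomial. The entries of $P(X)$ are strongly dependent, already for the commutator $X_1X_2-X_2X_1$. Cook, Guionnet and Husson [7] treated quadratic polynomials in complex Gaussian (Ginibre) matrices, and Han [9, Theorem 1.3] removed the restriction on the degree.

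**Theorem 1.2.** *Let $Z$ be a tuple of independent complex Ginibre matrices, and let $z\ne P(0)$. There are $c,C>0$ such that, for large $N$ and all $s>0$,*
$$\mathbf P\big(s_{\min}(P(Z)-z)\le s\big)\le C(N^Cs^c+e^{-cN}).$$

The paper [9] also treats entries with a bounded density on $\mathbb C$. Its Section 1.2 asks about the point $z=P(0)$, about adjoints, and about laws without a density, such as the Bernoulli law, where arithmetic and algebraic obstructions occur together. Convergence of the eigenvalue distribution has since been obtained for polynomials in GUE matrices [6], and for Wigner matrices and polynomials with adjoints under bounded densities [10]. These works do not cover discrete entries. To our knowledge, for a general $P$ it was not known whether the singularity probability of $P(X)$ tends to zero for sign matrices.

The aim of this paper is to settle the invertibility problem for all subgaussian laws. We allow $P$ to be a matrix over $\mathbb C\langle x_1,\dots,x_d\rangle$. Its *inner rank* $\operatorname{rk}P$ is the least $r$ such that $P$ is a product of a matrix with $r$ columns and a matrix with $r$ rows. An $n\times n$ matrix is *full* if $\operatorname{rk}P=n$. Every nonzero polynomial is full, and a square matrix that is not full is singular at every $X$.

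**Theorem 1.3.** *Let $X$ be given by (1.1) and let $P$ be full. There are $c,C>0$, depending only on $P$ and the law of $\xi$, such that for all $N\ge1$ and $s\ge0$,*
$$\mathbf P\big(s_{\min}(P(X))\le s\big)\le N^Cs^c+Ce^{-cN}.\tag{1.2}$$
*In particular, $\mathbf P(\det P(X)=0)\le Ce^{-cN}$.*

**Remark 1.4.** The exponential order cannot be improved. Suppose that the $X_k$ are independent sign matrices and $P(0)=0$. With probability $2^{-dN}$ the first two columns agree in each $X_k$, and then $P(X)$ is singular. We make no attempt to optimize $c$ and $C$.

Theorem 1.3 determines the exact rank of any polynomial matrix.

**Corollary 1.5.** *Let $X$ be given by (1.1) and let $P$ be any rectangular matrix over $\mathbb C\langle x_1,\dots,x_d\rangle$. Then $\operatorname{rank}P(X)=N\operatorname{rk}P$ with probability at least $1-Ce^{-cN}$.*

Symmetry brings a new phenomenon. The commutator of two real symmetric matrices is antisymmetric, so it is singular whenever $N$ is odd. Our second theorem shows that parity is the only obstruction. It concerns tuples of symmetric and antisymmetric matrices, which cover real and complex Wigner matrices, as well as i.i.d. matrices together with their adjoints (see Hypothesis 2.1 and the examples after it).

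**Theorem 1.6.** *Let $X$ satisfy* (SYM) *of Hypothesis 2.1 and let $P$ be full. There are $c,C>0$ such that for all even $N$ and all $s\ge0$,*
$$\mathbf P\big(s_{\min}(P(X))\le s\big)\le N^Cs^c+Ce^{-c\sqrt N}.\tag{1.3}$$
*Moreover, one of the following holds.*

*(i) The bound (1.3) also holds for all odd $N$.*

*(ii) For every odd $N$, $\det P$ vanishes at all tuples with the prescribed symmetries.*

*Case (ii) occurs exactly when the linearization of $P$ has an odd diagonal block, in the sense of Section 2.2.*

**Corollary 1.7.** *The bound (1.3) holds for all $N$ for every nonzero polynomial in independent complex Wigner matrices as in Example 2.2. The commutator of two independent symmetric sign matrices of even order is singular with probability at most $Ce^{-c\sqrt N}$.*

For one symmetric matrix, the problem was studied by Costello, Tao and Vu [8] and by Vershynin [18]. The rate $e^{-c\sqrt N}$ was reached in [4], the exponential rate in [2, 3], and the sharp exponent for signs is given in [16]. So Theorem 1.6 is weaker than what is known for $P=x_1$, and we do not obtain the exponential rate for general $P$ under (SYM).

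Our strategy shares an idea with the work of Hu, Nualart, Tindel and Xu [11] on density convergence in the Breuer–Major theorem. They show that a polynomial in Gaussian noise is rarely small by cutting the noise into ordered blocks and multiplying conditional small ball bounds. Each bound is supplied by a term of top degree, which the conditioning does not affect. We apply this last idea to the determinant, viewed as a polynomial of bounded degree in one row of $X$. The Carbery–Wright inequality used in [11] fails for discrete laws, and two ingredients take its place:

- The linear slices of the derivatives of the determinant are components of null vectors of a linear pencil with few rows removed. No such component can concentrate on few coordinates.
- These components also have no arithmetic structure. After decoupling, the top-degree term therefore satisfies a small ball bound down to exponentially small scales.

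Several tools are borrowed. The reduction to irreducible blocks and the use of a dimension surplus appear in [9]. The nets indexed by arithmetic scale are from [17], decoupling is from [8], and row-by-row exposure of a symmetric matrix is used in [4]. The algebra in Lemmas 2.4 and 2.6 belongs to the theory of stable quiver representations [13].

Section 2 collects preliminaries on pencils and small ball inequalities. Section 3 studies null vectors, and Section 4 proves the main results.

## 2. Preliminaries

We write $[N]=\{1,\dots,N\}$ and view $x\in\mathbb C^m\otimes\mathbb C^N$ as a list of vectors $x_j\in\mathbb C^m$, $j\in[N]$. It is *supported on $J$* if $x_j=0$ for $j\notin J$. Its *components* are the vectors $\theta^Tx=(\theta^Tx_j)_j\in\mathbb C^N$. A matrix $M\in M_m\otimes M_N$ has blocks $M_{ij}\in M_m$, and $E_{ij}$ denotes a matrix unit. Vectors, including lists of small matrices, carry the Euclidean norm.

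Constants $c,C>0$ may change from line to line. We always take $N$ large, since small $N$ can be absorbed in $C$.

### 2.1. The models

**Hypothesis 2.1.** The real matrices $X_k(i,j)=N^{-1/2}\xi_{ij,k}$ satisfy one of the following conditions.

(IID) The $\xi_{ij}$ are independent copies of $\xi$. We then set $\sigma_k=0$ and $h=N$.

(SYM) There are signs $\sigma_k\in\{-1,1\}$ with $X_k^T=\sigma_kX_k$. The $\xi_{ij}$, $i\le j$, are independent and uniformly subgaussian, and those with $i<j$ are copies of $\xi$. If $\xi'$ is an independent copy of $\xi$, the law of $\xi-\xi'$ is invariant under $\sigma=\operatorname{diag}(\sigma_k)$. We then set $h=\sqrt N$.

**Example 2.2.** The invariance in (SYM) is automatic when $\xi$ has independent coordinates. This covers independent real Wigner matrices. It also covers complex Wigner matrices $(X_1+\mathrm iX_2)/\sqrt2$, with $X_1$ symmetric, $X_2$ antisymmetric and $X_1,X_2$ independent.

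**Example 2.3.** A complex matrix with centered i.i.d. subgaussian entries is a linear combination of one or two matrices as in (IID). Hence Theorem 1.3 extends Theorem 1.2 to every such law and, whenever $P-z\ne0$, to $z=P(0)$. For a real i.i.d. matrix $Z$, the pair $(Z\pm Z^T)/\sqrt2$ satisfies (SYM). So Theorem 1.6 applies to polynomials in i.i.d. matrices and their adjoints.

The standard net bound for subgaussian matrices gives a constant $C_0$ with
$$\mathbf P\big(\max_k\|X_k\|>C_0\big)\le e^{-N}.\tag{2.1}$$

### 2.2. Linear pencils

A *pencil* is a matrix $L=A_0+\sum_{k=1}^dA_kx_k$ with complex $m'\times m$ coefficients. We put
$$L(X)=A_0\otimes\mathrm{Id}+\sum_{k\ge1}A_k\otimes X_k,\qquad LV=\sum_{k\ge0}A_kV$$
for a subspace $V\subset\mathbb C^m$. Call $L$ *nonshrinking* if $\dim LV\ge\dim V$ for all $V$, and *expanding* if $\dim LV>\dim V$ for all $V\ne0$. A square nonshrinking pencil is *irreducible* if the inequality is strict for $0\ne V\ne\mathbb C^m$. Two pencils are *equivalent* if they differ by invertible constant factors on the left and right.

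We use the following facts from [5]; see also [15, Section 2].

- A square pencil is full if and only if it is nonshrinking.
- If $P$ is full, then $P\oplus\mathrm{Id}=U_1LU_2$ for a full pencil $L$ and matrices $U_1,U_2$ invertible over $\mathbb C\langle x_1,\dots,x_d\rangle$. We call $L$ a *linearization* of $P$.
- Every matrix $P$ has a full square submatrix of order $\operatorname{rk}P$.

By splitting repeatedly along subspaces with $\dim LV=\dim V$, we may take a linearization to be block triangular with irreducible diagonal blocks.

Irreducibility means that no equivalent pencil has an $a\times b$ zero block with $a,b\ge1$ and $a+b\ge m$. It is therefore preserved by transposing or conjugating the coefficients. Under (SYM), put
$$L^\tau=A_0^T+\sum_{k\ge1}\sigma_kA_k^Tx_k,\qquad\text{so that}\quad L(X)^T=L^\tau(X).$$
Call an irreducible pencil *odd* if it has odd order and is equivalent to a pencil with $L^\tau=-L$. An odd pencil is singular at $X$ whenever $N$ is odd.

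**Lemma 2.4.** *Let $L$ be irreducible and nonconstant.*

*(i) We have $\bigcap_{k\ge1}\ker A_k=0$ and $\sum_{k\ge1}\operatorname{ran}A_k=\mathbb C^m$. The first identity also holds for every expanding pencil.*

*(ii) If $R'L=LR$ with constant matrices $R,R'$, then $R=R'=\lambda\,\mathrm{Id}$ for some $\lambda\in\mathbb C$.*

*(iii) If $L^\tau$ is equivalent to $L$, then $L$ is equivalent to a pencil with $L^\tau=\pm L$.*

*Proof.* (i) A common null vector spans a line $V$ with $\dim LV\le1$. This contradicts expansion, and it contradicts irreducibility if $m\ge2$. The case $m=1$ is clear. Transposition gives the second identity.

(ii) Subtract an eigenvalue of $R$ from both matrices, so that $V=\ker R\ne0$. Then $LV\subset\ker R'$ and $\operatorname{ran}R'=L(\operatorname{ran}R)$. Hence $\dim LV\le\dim\ker R'\le\dim V$. It follows that $V=\mathbb C^m$ and $R=R'=0$.

(iii) If $L^\tau=ULV$, then $L=(V^TU)L(VU^T)$, so $VU^T=\lambda\,\mathrm{Id}$ by (ii). Thus $(UL)^\tau=\lambda UL$. Applying $\tau$ again gives $\lambda^2=1$. ∎

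For a matrix $R$, let $\nu(R,\beta)$ be the largest dimension of a subspace on which $\|Rx\|\le\beta\|x\|$. This number changes by at most $r$ under a perturbation of rank $r$, or when $r$ rows or columns are deleted.

**Lemma 2.5.** *Let $Y_1,\dots,Y_e$ be real $N\times N$ matrices, each symmetric or antisymmetric. Assume that the vectors $\sqrt N(Y_k(i,j))_k$, $i\le j$, are independent and uniformly subgaussian, and are centered with identity covariance for $i<j$. Let $T$ be a nonshrinking pencil in $e$ variables. For each $\delta>0$ there is $\beta>0$ such that $\mathbf E\,\nu(T(Y),\beta)\le\delta N$ for large $N$.*

*Proof.* Make $T$ square by appending columns of distinct new variables, evaluated at independent Wigner matrices. The pencil remains nonshrinking, and $\nu$ does not decrease.

Multiply the antisymmetric matrices by $\mathrm i$. The resulting Hermitian matrices $W_k$ converge in expected moments to a free semicircular family. This is [1, Theorem 5.4.2], whose proof uses only moment bounds, independence between positions, and the identity $\mathbf E[W_k(i,j)W_l(j,i)]=\delta_{kl}/N$ for $i\ne j$. By [15, Theorem 1.1], a full pencil evaluated at a free semicircular family has trivial kernel. So the limiting singular value distribution has no atom at zero. ∎

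### 2.3. A key lemma

Let $\mathcal F$ be a finite family of pairwise inequivalent, nonconstant, irreducible $m\times m$ pencils. We define a pencil acting on tuples $Y=(Y^F)_{F\in\mathcal F}$ of $m\times m$ matrices by
$$T_{\mathcal F}Y=\Big((FY^F)_{F\in\mathcal F},\ \sum_{F}\operatorname{tr}Y^F\Big),$$
where the trace is part of the constant coefficient.

**Lemma 2.6.** *The pencil $T_{\mathcal F}$ is expanding.*

*Proof.* Let $\mathbf L$ be $T_{\mathcal F}$ without its last row. It is a direct sum of members of $\mathcal F$, one for each column of each $Y^F$. Let $\pi$ be the projection on one summand, carrying the pencil $F$. For a subspace $U$, put $U_1=U\cap\ker\pi$. Then
$$\dim\mathbf LU\ge\dim\mathbf LU_1+\dim F(\pi U).\tag{2.2}$$
By induction on the number of summands, $\mathbf L$ is nonshrinking. Since $T_{\mathcal F}U$ projects onto $\mathbf LU$, it suffices to show that $(0,1)\in T_{\mathcal F}U$ whenever $\dim\mathbf LU=\dim U>0$. We may take $U$ minimal with this property.

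If $\pi U\ne0$, then (2.2) forces $\pi U=\mathbb C^m$ and $U_1=0$. Hence $\pi$ gives an equivalence between $\mathbf L:U\to\mathbf LU$ and $F$. All summands on which $U$ projects nontrivially therefore carry the same $F$, and these projections are proportional by Lemma 2.4(ii). Thus $U=\{vf^T:v\in\mathbb C^m\}$ in the slot $Y^F$, for some $f\ne0$.

By Lemma 2.4(i), $T_{\mathcal F}U$ contains all $(vf^T,0)$. It also contains all $(A_0vf^T,f^Tv)$, where $A_0$ is the constant coefficient of $F$. So it contains $(0,1)$. ∎

### 2.4. Small ball inequalities

For $y\in\mathbb R^N$ and $I\subset[N]$, put
$$e_I(y)=\sum_{j\in I}\operatorname{dist}(y_j,\mathbb Z)^2.$$
The next lemma is a version of the Halász and Esseen bounds, averaged over the set of summands.

**Lemma 2.7.** *Let $r,r'\le K$. Let $A_1,\dots,A_d$ be real $r'\times r$ matrices with $\|A_k\|\le K$ and $\sum_k|A_k^T\varphi|^2\ge|\varphi|^2/K$ for all $\varphi$. Let $v\in\mathbb R^r\otimes\mathbb R^N$ satisfy*
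$$e_I(\theta^Tv)\ge\min(\kappa|\theta|^2,\varepsilon N)\qquad\text{for all }|\theta|\le D.\tag{2.3}$$
*For $J\subset I$ and $\delta\ge\sqrt{\varepsilon N}/D$, define*
$$a(J)=\sup\mathbf E\exp\Big(-\delta^{-2}\Big|b+\sum_{j\in J}\sum_k\eta_{j,k}A_kv_j\Big|^2\Big).$$
*The supremum is over $b\in\mathbb R^{r'}$ and over independent vectors $\eta_j$, each distributed as $\xi$ or, under* (SYM), *as $\sigma\xi$. If $J$ is a uniformly random subset of $I$ of size $t$, then*
$$\mathbf E\,a(J)\le\big(C\delta\sqrt{N/t}\big)^{r'}+Ce^{-c\varepsilon t},$$
*where $c,C$ depend only on $K$, $\kappa$ and the law of $\xi$.*

*Proof.* Put $z=\xi-\xi'$. For $f\in\mathbb R^d$,
$$|\mathbf Ee^{2\pi\mathrm i\langle\eta_j,f\rangle}|^2=\mathbf E\cos(2\pi\langle z,f\rangle)\le1-8\,\mathbf E\operatorname{dist}(\langle z,f\rangle,\mathbb Z)^2.$$
Let $g$ be a standard Gaussian vector in $\mathbb R^{r'}$, and set $\varphi=g/(\sqrt2\pi\delta)$ and $\theta(z)=\sum_kz_kA_k^T\varphi$. Since $e^{-|x|^2/\delta^2}=\mathbf E_ge^{2\pi\mathrm i\langle x,\varphi\rangle}$, we get
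$$a(J)\le\mathbf E_g\prod_{j\in J}e^{-4\alpha_j},\qquad\alpha_j=\mathbf E_z\operatorname{dist}(\theta(z)^Tv_j,\mathbb Z)^2\le\tfrac14.$$
By Maclaurin's inequality, the average of the product over $J$ is at most $\exp(-2(t/N)\sum_{j\in I}\alpha_j)$.

The Paley–Zygmund inequality shows that $c|\varphi|\le|\theta(z)|\le C|\varphi|$ with probability at least $c$. So (2.3) gives $\sum_{j\in I}\alpha_j\ge c\min(|\varphi|^2,\varepsilon N)$ when $|\varphi|\le D/C$. Therefore
$$\mathbf E\,a(J)\le\mathbf Ee^{-c(t/N)|g|^2/\delta^2}+e^{-c\varepsilon t}+\mathbf P(|g|>c\delta D),$$
and the claim follows. ∎

We also need the decoupling inequality of [8].

**Lemma 2.8.** *Let $R$ be a complex polynomial of degree at most $p$ in independent vectors $\eta_j$, and let $B$ be its $p$th differential. Let $J_1,\dots,J_p$ be disjoint index sets. Put $w_a=((\eta_j-\eta_j')\mathbf 1_{j\in J_a})_j$, where $\eta'$ is an independent copy of $\eta$. Then for all $s\ge0$,*
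$$\mathbf P(|R(\eta)|\le s)^{2^p}\le\mathbf P\big(|B(w_1,\dots,w_p)|\le2^ps\big).$$

*Proof.* Apply the Cauchy–Schwarz inequality once for each $J_a$. The left side is at most the probability that $|R|\le s$ at all $2^p$ points obtained by choosing $\eta$ or $\eta'$ on each $J_a$. The alternating sum of these values is $\pm B(w_1,\dots,w_p)$. ∎

## 3. Structure of null vectors

Throughout this section Hypothesis 2.1 is in force. We first show that vectors in the range of an expanding pencil are spread over many coordinates.

**Proposition 3.1.** *Let $T$ be an expanding $m'\times m$ pencil. There is $c>0$ such that, with probability at least $1-e^{-cN}$, every $x\in\mathbb C^m\otimes\mathbb C^N$ satisfies*
$$\#\big\{j:|(T(X)x)_j|\ge c\|x\|/\sqrt N\big\}\ge cN.$$

*Proof.* Put $n=2m+2$ and split $[N]$ into consecutive blocks $B_a$, $a\in\mathbb Z/n\mathbb Z$, whose sizes differ by at most one. Let $R_a$ be $T(X)$ with the rows indexed by $B_a\cup B_{a+1}$ removed.

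We claim that for each $\delta>0$ there are $\beta,c>0$ such that
$$\mathbf P(\nu(R_a,\beta)>\delta N)\le e^{-cN}.\tag{3.1}$$
Trim the blocks to equal size, which changes $\nu$ by a bounded amount. Write each block of each $X_k$ through its symmetric and antisymmetric parts. Then $R_a$ is a pencil $T^\sharp$ evaluated at a tuple as in Lemma 2.5. Its coefficients span the space generated by $A_0\otimes\Pi$, where $\Pi:\mathbb C^n\to\mathbb C^{n-2}$ is a coordinate projection, and by all $A_k\otimes E$ with $k\ge1$ and $E$ an $(n-2)\times n$ matrix.

Let $U\ne0$ be a subspace of $\mathbb C^m\otimes\mathbb C^n$. Let $V$ be minimal with $U\subset V\otimes\mathbb C^n$, and put $V'=\sum_{k\ge1}A_kV$. Then $T^\sharp U$ contains $V'\otimes\mathbb C^{n-2}$. Also, $A_0\otimes\Pi$ maps $V\otimes\mathbb C^n$ onto $(TV/V')\otimes\mathbb C^{n-2}$. Consequently
$$\dim T^\sharp U\ge\dim U+(n-2)\dim TV-n\dim V\ge\dim U+n-2-2m=\dim U.$$
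So $T^\sharp$ is nonshrinking, and Lemma 2.5 gives $\mathbf E\,\nu(R_a,\beta)\le\delta N/2$ for a suitable $\beta$. Changing the entries with $\max(i,j)=l$ perturbs $R_a$ by rank at most $m+m'$. Azuma's inequality now gives (3.1).

Next, condition on all entries except those in $B_{a+1}\times B_a$ and, under (SYM), their mirror images. This determines $R_a$. Fix $y$ with $\|y_{B_a}\|\ge1/(2\sqrt n)$. The vectors $(T(X)y)_j$, $j\in B_{a+1}$, are conditionally independent. By Lemma 2.4(i) and the Paley–Zygmund inequality, each has norm at least $c_1/\sqrt N$ with probability at least $c_1$. Hence, outside an event of conditional probability $e^{-c_2N}$,
$$\#\big\{j:|(T(X)y)_j|\ge c_1/\sqrt N\big\}\ge c_2N.\tag{3.2}$$
Here $c_1,c_2$ depend only on $T$ and the law of $\xi$.

Let $C_1$ bound $\|T(X)\|$ when $\max_k\|X_k\|\le C_0$. Choose $\rho\le1/(2\sqrt n)$ with $16\rho^2C_1^2/c_1^2\le c_2/2$. For $|S|\le\delta N$, remove from $R_a$ the rows indexed by $S$. Let $\mathcal K_{a,S}$ be the span of the right singular vectors of the remaining matrix with singular value at most $\beta$. Outside the event in (3.1), its dimension is at most $(m'+1)\delta N$. So
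$$\{y\in\mathcal K_{a,S}:\|y\|\le1,\ \|y_{B_a}\|\ge1/(2\sqrt n)\}$$
has a $\rho$-net of size at most $(3/\rho)^{2(m'+1)\delta N}$, determined by the conditioning. Take $\delta<c_2/2$ so small that, for each $a$, the nets for all $S$ together contain at most $e^{c_2N/2}$ points. Fix the corresponding $\beta$. Outside an exponentially unlikely event, (3.2) holds at all net points and $\|T(X)\|\le C_1$.

Put $c=\min(\delta,\beta\rho,c_1/2)$. Suppose that a unit vector $x$ violates the conclusion, and let $S$ be the set of indices counted there. Choose $a$ with $\|x_{B_a}\|\ge n^{-1/2}$. Then $\operatorname{dist}(x,\mathcal K_{a,S})\le c/\beta\le\rho$, so $x$ is within $2\rho$ of a net point $y$. At most $c_2N/2$ indices satisfy $|(T(X)(x-y))_j|\ge c_1/(2\sqrt N)$. By (3.2), $|S|\ge c_2N/2>\delta N$, a contradiction. ∎

We turn to arithmetic structure. Fix $K\ge1$. A real $r\times r$ pencil is *$K$-admissible* if $r\le K$, all its coefficients have norm at most $K$, and $\sum_{k\ge1}|A_k^T\varphi|^2\ge|\varphi|^2/K$ for all $\varphi\in\mathbb R^r$. A vector $v\in\mathbb R^r\otimes\mathbb R^N$ is *$K$-regular* if, for every $\theta\in\mathbb R^r$, we have $\|\theta^Tv\|=|\theta|$ and at least $N/K$ indices satisfy $|\theta^Tv_j|\ge|\theta|/(K\sqrt N)$.

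**Proposition 3.2.** *For each $K$ there are $\kappa,\varepsilon,c>0$ such that the following holds with probability at least $1-2e^{-N}$. Let $F$ be $K$-admissible, let $v$ be $K$-regular, and suppose that $F(X)v$ is supported on at most $KN/h$ indices. Then every real component $y$ of $v$ satisfies*
$$e_I(y)\ge\min(\kappa\|y\|^2,\varepsilon N)\qquad\text{whenever }\|y\|\le e^{ch}\text{ and }|[N]\setminus I|\le\varepsilon N.\tag{3.3}$$

*Proof.* Put $\rho=1/(2\sqrt{2K})$ and $\kappa=1/(4K^3)$. If $\|y\|\le\rho\sqrt N$, regularity and Markov's inequality give at least $N/(2K)$ indices with $\|y\|/(K\sqrt N)\le|y_j|\le1/2$. Hence $e_I(y)\ge\kappa\|y\|^2$ when $|[N]\setminus I|\le N/(4K)$.

Let $\varepsilon\le\kappa\rho^2$ and $c\le1$ be chosen below, and put $D_0=e^{ch}$. It suffices to show that
$$e_{[N]}(y)>\varepsilon N\qquad\text{for }\rho\sqrt N\le\|y\|\le D_0.\tag{3.4}$$
Indeed, each index contributes at most $1/4$, so (3.3) then holds with $\varepsilon/2$. In the rest of the proof, the constants $C$ do not depend on $\varepsilon$ or $c$.

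Suppose that (3.4) fails, and consider a violating component of least norm. Then for some dyadic multiple $D$ of $\rho\sqrt N$ in $[\rho\sqrt N,D_0]$, the vector $v$ belongs to the following set $\Sigma_D$. It consists of the regular vectors that satisfy (2.3) with $I=[N]$ and have $e_{[N]}(\theta^Tv)\le\varepsilon N$ for some $D\le|\theta|\le2D$. Put $\delta=\sqrt{\varepsilon N}/D$, so that $D_0^{-1}\le\delta\le1$.

To cover $\Sigma_D$, round $\theta$ to $\theta'\in\mathbb Z^r$, for which there are at most $(CD_0)^r$ choices. The component of $v$ in the unit direction $\theta'/|\theta'|$ is within $4\delta$ of $z/|\theta'|$, for some $z\in\mathbb Z^N$ with $\|z\|\le CD$. There are at most $(CD/\sqrt N)^N=(C\sqrt\varepsilon/\delta)^N$ such points $z$. Cover the components in the $r-1$ orthogonal directions by ordinary $\delta$-nets. We obtain a $C\delta$-net contained in $\Sigma_D$, of size at most
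$$(C\sqrt\varepsilon)^N\delta^{-rN}.\tag{3.5}$$
Take also a $\delta$-net of the admissible pencils, of size at most $C^N$.

Suppose that $\max_k\|X_k\|\le C_0$ and that $F(X)v$ is supported on $S$. Then some net points $F',v'$ satisfy
$$\sum_{j\notin S}|\zeta_j|^2\le C\delta^2N,\qquad\zeta_j=\sqrt N(F'(X)v')_j.$$
For fixed $F',v',S$, the probability of this event is at most
$$C^N\,\mathbf E\prod_{j\notin S}e^{-|\zeta_j|^2/\delta^2}.\tag{3.6}$$
We apply Lemma 2.7 to $F'$ and $v'$. Take $c$ so small, in terms of $\varepsilon$, that the last term in that lemma is at most $\delta^r$ for $t\ge h$. For these $t$ we have $\mathbf E\,a(J)\le b_t:=(C\delta\sqrt{N/t})^r$, with $C\ge1$.

Under (IID) the rows are independent, so the expectation in (3.6) is at most $b_N^{N-|S|}$.

Under (SYM), let $\pi$ be an ordering of $[N]$ and put $J_t=\{\pi(1),\dots,\pi(t)\}$. Expose the rows in the order $\pi(N),\pi(N-1),\dots$. When row $\pi(t+1)$ is reached, its entries in the columns $J_t$ are independent of everything exposed so far. Successive conditioning bounds the expectation in (3.6) by
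$$\prod_{h\le t<N,\ \pi(t+1)\notin S}a(J_t)\le\delta^{-r|S|}\prod_{h\le t<N}\max(a(J_t),b_t).$$
For a uniformly random ordering, the factor with index $t$ on the right has mean at most $2b_t$. By Jensen's inequality for the logarithm, some ordering makes the last product at most $\prod_t2b_t$. Moreover, $\prod_{t\le N}(N/t)\le e^N$.

In both models, (3.6) is therefore at most $C^N\delta^{rN-CN/h}$. Since $\delta^{-1}\le e^h$, this is at most $C^N\delta^{rN}$. Multiply by (3.5) and sum over $r$, $D$, $F'$ and $S$. The total is at most $(C\sqrt\varepsilon)^N$, which is at most $e^{-N}$ for small $\varepsilon$. Together with (2.1), this proves the claim. ∎

We now combine the two propositions. Let $L$ be a nonconstant irreducible $m\times m$ pencil. Under (SYM), Lemma 2.4(iii) lets us assume that either $L^\tau=\pm L$ or $L^\tau$ is not equivalent to $L$.

Let $\mathcal F$ be a set of representatives for the equivalence classes of $L,\bar L$ and, under (SYM), of $L^\tau,\bar L^\tau$. We choose it to contain $L$, and also $L^\tau$ when this is inequivalent to $L$. Call $x$ a *$J$-null vector of type $F$* if $F(X)x$ is supported on $J$. Define
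$$\mathcal Y_J=\Big\{\Big(\sum_{F\in\mathcal F}\operatorname{tr}Y^F_j\Big)_{j\in[N]}:\ Y^F\in M_m\otimes\mathbb C^N\text{ has $J$-null columns of type }F\Big\}.$$
This is the span of all components of $J$-null vectors. Equivalent pencils yield the same components, so $\mathcal Y_J$ is invariant under complex conjugation.

**Proposition 3.3.** *There is $K_0$ such that, for every $K$, there are $\kappa,\varepsilon,c>0$ and an event $\Omega$ of probability at least $1-e^{-cN}$ on which $\max_k\|X_k\|\le C_0$ and the following hold.*

*(a) If $|J|\le cN$ and $y\in\mathcal Y_J$ is defined by $Y=(Y^F)$, then at least $cN$ indices satisfy $|y_j|\ge c\|Y\|/\sqrt N$.*

*(b) If $|J|\le KN/h$, every real $y\in\mathcal Y_J$ satisfies (3.3).*

*(c) $\dim\ker L(X)\le K_0N/h$.*

*Proof.* Part (a) is Proposition 3.1 applied to $T_{\mathcal F}$, which is expanding by Lemma 2.6.

For (b), let $y\in\mathcal Y_J$ be real and nonzero. It is a sum of components of at most $4m$ $J$-null vectors. Add their conjugates, transported to the types in $\mathcal F$, and orthonormalize within each type. Stacking the resulting vectors gives $x\in\mathbb C^r\otimes\mathbb C^N$ with $r\le8m^2$. Its components form a conjugation-invariant space containing $y$.

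By orthonormality, $\theta^Tx$ is defined by a tuple $Y$ with $\|Y\|=|\theta|$. So (a) gives $c|\theta|\le\|\theta^Tx\|\le C|\theta|$. Choose a real orthonormal basis of the component space and stack it into $v\in\mathbb R^r\otimes\mathbb R^N$. Then $x_j=Rv_j$ with $\|R\|,\|R^{-1}\|\le C$. By (a), $v$ is $K'$-regular for a constant $K'$.

Let $\mathbf A_k$ be the coefficients of the direct sum of the types occurring in $x$. Consider the real quadratic form
$$q(\zeta)=\sum_{k\ge1}|\operatorname{Re}(\zeta^*\mathbf A_kR)|^2\qquad\text{on }\mathbb C^r\cong\mathbb R^{2r}.$$
Lemma 2.4(i) gives $q(\zeta)+q(\mathrm i\zeta)\ge c|\zeta|^2$. The span of the eigenvectors of $q$ with eigenvalue below $c/2$ thus meets its multiple by $\mathrm i$ trivially, and has real dimension at most $r$. Choose $r$ real-orthonormal eigenvectors with eigenvalue at least $c/2$ as the columns of a matrix $\Phi$.

The real pencil $F$ with coefficients $\operatorname{Re}(\Phi^*\mathbf A_kR)$ is $K'$-admissible after enlarging $K'$. Since $X$ and $v$ are real, $F(X)v$ is supported on $J$. Proposition 3.2, with constant $\max(K,K')$, gives (b).

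For (c), use (b) with $K=1$ and $J=\emptyset$. By (a), taking a fixed nonzero component is injective on $\ker L(X)$. So the real vectors of $\mathcal Y_\emptyset$ form a space of dimension $r\ge\dim\ker L(X)$. Its ball of radius $e^{ch}/2$ contains a $\sqrt N$-separated set of at least $(e^{ch}/(2\sqrt N))^r$ points.

Partition $(\mathbb R/\mathbb Z)^N$ into $C^N$ cubes of side less than $\sqrt{\min(\kappa,\varepsilon)}$. No two of these points lie in the same cube, since their difference would violate (3.3). Hence $r\le K_0N/h$. ∎

## 4. Proof of Theorems 1.3 and 1.6

We prove both theorems together, in five steps.

*Step 1: Reduction to an irreducible pencil.* Take a block triangular linearization of $P$ with $b$ irreducible diagonal blocks $L_a$. The matrix $P(X)$ is singular exactly when some $L_a(X)$ is. If $\max_k\|X_k\|\le C_0$, inverting the triangular matrix gives
$$s_{\min}(P(X))\ge c\min\big(1,\min_as_{\min}(L_a(X))\big)^b.$$
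Constant irreducible blocks are nonzero scalars. An odd block makes $\det P$ vanish identically for odd $N$.

It therefore suffices to prove two bounds for $M=L(X)$, where $L$ is nonconstant, irreducible and normalized as in Section 3:
$$\mathbf P(\det M=0)\le Ce^{-ch},\quad\text{unless (SYM) holds and both $L$ and $N$ are odd},\tag{4.1}$$
$$\mathbf P(0<s_{\min}(M)\le s)\le N^Cs^c+Ce^{-ch}.\tag{4.2}$$
Let $\Omega$ be given by Proposition 3.3 with $K=2K_0+2m+1$. We regard it as a set of values of the entries.

*Step 2: Derivatives of the minors.* Fix $i\in[N]$. Freeze all independent entries except $u=(\xi_{ij})_{j\ne i}$, and write $M=M(u)$. Then
$$\partial_{jk}M=H_{jk}:=N^{-1/2}A_k\otimes(E_{ij}+\sigma_kE_{ji}).$$
Since $M(u)-M(0)$ has rank at most $2m$, every minor $Q(u)$ of $M(u)$ has degree at most $2m$.

Let $S\subset[N]$ contain the indices of the rows and columns deleted in $Q$. Fix a point $u^*$, and compute the spaces $\mathcal Y_J$ at $u^*$. For $J\subset[N]\setminus\{i\}$, put $J^+=S\cup\{i\}$ under (IID), and $J^+=S\cup\{i\}\cup J$ under (SYM).

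Let $w$ be supported on $J$. Let $\Gamma$ be the adjugate of the submatrix defining $Q$ at $u^*+w$, padded with zeros. Then
$$\sqrt N\,\partial_{jk}Q(u^*+w)=\operatorname{tr}(\Gamma_{ji}A_k)+\sigma_k\operatorname{tr}(\Gamma_{ij}A_k).\tag{4.3}$$
The $i$th block column of $M(u^*+w)\Gamma$ is supported on $S\cup\{i\}$. All nonzero rows of $M(u^*+w)-M(u^*)$ have indices in $J^+$. So the columns of $(\Gamma_{ji}A_k)_j$ are $J^+$-null of type $L$. Under (SYM), the same argument applies to $\Gamma^T$ and $L^\tau$.

Thus, for each $k$, the vector in (4.3), indexed by $j\ne i$, is the restriction of an element of $\mathcal Y_{J^+}$. This linear space does not depend on $w$, so we may differentiate in $w$. If $B$ is the $p$th differential of $Q$ at $u^*$ and $w_2,\dots,w_p$ are supported on $J$, we obtain
$$B(w,w_2,\dots,w_p)=\sum_{j\ne i}\sum_ky^k_jw_{j,k}\quad\text{for all }w,\qquad\text{with }y^k\in\mathcal Y_{J^+}.\tag{4.4}$$

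*Step 3: Block decomposition and conditional small ball bounds.* Assume that $u^*$, together with the frozen entries, belongs to $\Omega$, and that $|S|\le2K_0N/h$. Let $1\le p\le2m$. Suppose that the largest modulus $q$ of a $p$th partial derivative of $Q$ at $u^*$ is positive. Let $R$ be the Taylor polynomial of order $p$ of $Q$ at $u^*$. We claim that
$$\mathbf P_u\big(|R(u)|\le\eta q\big)\le CN\eta^c+Ce^{-ch}\qquad\text{for all }\eta\ge0,\tag{4.5}$$
with constants independent of $Q$, $u^*$ and the frozen entries.

Put $t=\lfloor\varepsilon h/(4m)\rfloor$. Choose $J_1,\dots,J_p$ successively, with $J_a$ a uniformly random subset of size $t$ of
$$I_a=[N]\setminus(\{i\}\cup J_1\cup\dots\cup J_{a-1}).$$
Define $w_1,\dots,w_p$ as in Lemma 2.8. Let $f_1,\dots,f_p$ be coordinate vectors with $|B(f_1,\dots,f_p)|=q$, and put
$$b_a=B(w_1,\dots,w_a,f_{a+1},\dots,f_p),\qquad0\le a\le p.$$

Condition on the first $a-1$ blocks and their vectors, and suppose that $b_{a-1}\ne0$. By (4.4), $b_a$ is a linear form in $w_a$. Its coefficient vectors belong to $\mathcal Y_{J^+}$ for a set with $|J^+|\le KN/h$, and one of its coefficients is $b_{a-1}$.

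Taking real or imaginary parts, we get a real form with coefficient vectors $y^k\in\mathcal Y_{J^+}$ and
$$\gamma:=\Big(\sum_k\|y^k\|^2\Big)^{1/2}\ge|b_{a-1}|/2.$$
Stack an orthonormal basis of the span of the $y^k$ into a vector $v$. Then $y^k=\gamma A_k'v$, with row vectors $A'_k$ satisfying $\sum_k|A_k'|^2=1$. By Proposition 3.3(b), $v$ satisfies (2.3) with $I=I_a$ and $D=e^{ch}$.

Apply Lemma 2.7 with $r'=1$ and $\delta=\max(2\lambda,\sqrt N/D)$, absorbing the independent copy in $w_a$ into the shift. For every $\lambda\ge0$, we find
$$\mathbf P\big(|b_a|\le\lambda|b_{a-1}|\ \big|\ \text{previous blocks}\big)\le C\sqrt N\lambda+Ce^{-ch}.$$
If $|b_p|\le\lambda^pq$, there is a first $a$ with $|b_a|\le\lambda|b_{a-1}|$, and for this $a$ we have $b_{a-1}\ne0$. Take $\lambda=2\eta^{1/p}$ and average Lemma 2.8 over the blocks. This gives
$$\mathbf P_u(|R(u)|\le\eta q)^{2^p}\le C\sqrt N\eta^{1/p}+Ce^{-ch},$$
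which proves (4.5).

*Step 4: Exact singularity.* Let $\mathcal E_i$ be the event that $\Omega$ holds and that some other real value of $u$ gives $M$ a larger rank. Fix frozen entries for which the section of $\mathcal E_i$ is nonempty. Choose $u^*$ in this section with maximal rank $r^*$.

Some minor $Q$ of order $r^*+1$ is not identically zero, although it vanishes on the whole section. By Proposition 3.3(c), its deleted rows and columns involve at most $2K_0N/h$ indices. Apply (4.5) with $p=\deg Q\ge1$ and $\eta=0$. Fubini's theorem yields $\mathbf P(\mathcal E_i)\le Ce^{-ch}$.

Now work on $\Omega\setminus\bigcup_i\mathcal E_i$, and suppose that $M$ is singular. Take nonzero $x\in\ker M$ and $x'\in\ker M^T$. If $x'^TH_{jk}x\ne0$, adding a small multiple of $H_{jk}$ would increase the rank. Hence
$$x_i'^TA_kx_j+\sigma_kx_j'^TA_kx_i=0\qquad\text{for all }i\ne j\text{ and }k\ge1.\tag{4.6}$$
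For fixed $i,k$,  the left side, as a vector indexed by $j$, belongs to $\mathcal Y_\emptyset$ and is supported on $\{i\}$. By Proposition 3.3(a), its defining tuple $Y$ vanishes.

Under (IID), or if $L^\tau$ is inequivalent to $L$, this gives $x\,(x_i'^TA_k)=0$ for all $i$ and $k\ge1$. Lemma 2.4(i) then forces $x'=0$, a contradiction.

If $L^\tau=\lambda L$ with $\lambda=\pm1$, then $\ker M=\ker M^T$, and we obtain instead
$$x\,(x_i'^TA_k)+\lambda x'\,(x_i^TA_k)=0\qquad\text{for all }i\text{ and }k\ge1.$$
When $\lambda=1$, the choice $x'=x$ gives the same contradiction. When $\lambda=-1$, so does any linearly independent pair $x,x'$. The only remaining possibility is that $M$ is antisymmetric with a one-dimensional kernel. Its rank is even, so $mN$ is odd. This proves (4.1).

*Step 5: The least singular value and conclusion.* Work on $\Omega$, with $M$ invertible. Put $G=M^{-1}$ and $Q=\det M$. By (4.3),
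$$\sqrt N\,\partial_{jk}Q/Q=\operatorname{tr}Y_j+\operatorname{tr}Y_j',\qquad Y_j=G_{ji}A_k,\quad Y_j'=\sigma_k(G^T)_{ji}A_k^T.$$
Under (IID) we have $Y'=0$. If $L^\tau=\pm L$, then $Y'=Y$. Otherwise $Y$ and $Y'$ have different types. In every case Proposition 3.3(a) gives
$$\max_{j\ne i}|\partial_{jk}Q|\ge c|Q|\,\|Y\|/N.$$
The ranges of the $A_k$, $k\ge1$, span $\mathbb C^m$, and some block column of $G$ has norm at least $\|G\|/\sqrt N$. So if $0<s_{\min}(M)\le s$, then for some $i$,
$$0<|Q|\le\omega\max_{j,k}|\partial_{jk}Q|,\qquad\omega=N^2s.\tag{4.7}$$

Let $\mathcal E_i'$ be the event that $\Omega$ and (4.7) hold. Put $\Lambda=\omega^{-1/(2m)}$. We may assume that $\Lambda\ge2N^2$, since otherwise (4.2) is trivial.

Fix frozen entries for which the section of $\mathcal E_i'$ is nonempty, and choose $u^*$ in it. Let $q_r$ be the largest modulus of an $r$th partial derivative of $Q$ at $u^*$. Then $q_1>0$. Choose $p\in\{1,\dots,2m\}$ maximizing $\Lambda^pq_p$, and put $q=q_p$. Thus $q_r\le q\Lambda^{p-r}$ for all $r\ge1$.

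For any $u$ in the section, the norm bound in $\Omega$ gives $\|u-u^*\|_1\le N^2$. Taylor's formula then yields
$$\max_{j,k}|\partial_{jk}Q(u)|\le2q\Lambda^{p-1},\qquad|Q(u)-R(u)|\le2qN^{2(p+1)}/\Lambda,$$
where $R$ is the Taylor polynomial of order $p$ at $u^*$. The first inequality and (4.7) give $|Q(u)|\le2q/\Lambda$. Therefore
$$|R(u)|\le4N^{4m+2}q/\Lambda$$
throughout the section. By (4.5) and Fubini's theorem, $\mathbf P(\mathcal E_i')\le N^Cs^c+Ce^{-ch}$. Summing over $i$ and adding $\mathbf P(\Omega^c)$ proves (4.2). By Step 1, both theorems follow. ∎

*Proof of Corollary 1.5.* A factorization of $P$ through $\operatorname{rk}P$ columns gives $\operatorname{rank}P(X)\le N\operatorname{rk}P$. For the reverse inequality, apply Theorem 1.3 to a full submatrix of order $\operatorname{rk}P$. ∎

*Proof of Corollary 1.7.* Linearize the polynomial in the complex Wigner matrices, and then substitute their real and imaginary parts. The diagonal blocks remain irreducible, because the span of their coefficients is unchanged.

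In any pencil equivalent to such a block, each nonconstant coefficient $A$ occurs in a term $A(x_1+\mathrm ix_2)/\sqrt2$ with $\sigma_1=1$ and $\sigma_2=-1$. The identity $L^\tau=-L$ would give both $A^T=-A$ and $A^T=A$. The block would then be a nonzero scalar, which does not satisfy that identity. So no block is odd, and case (i) of Theorem 1.6 holds.

The statement on commutators is (1.3) with $s=0$. ∎
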